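\documentclass[fontsize=11pt,DIV=13,paper=letter]{scrartcl}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\enc}{\operatorname{enc}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\mat}[4]{\begin{bmatrix}#1&#2\\#3&#4\end{bmatrix}}

\begin{document}

\title{\Large The Membership Problem for $2\times 2$ matrices\\ over subrings of the rationals}
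\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We settle the membership problem for semigroups of nonsingular $2\times2$ matrices over every subring of $\Q$. Over $\Z$, where Potapov and Semukhin proved decidability, the problem is PSPACE-complete. Over every other subring it is undecidable. In fact, for each prime $p$, no algorithm decides whether the identity matrix is a nonempty product of given matrices from $\SL(2,\Z[1/p])$.

The undecidability proof hides a tiling in the $p$-adic digits of the reciprocal of an integer. The complexity bounds come from cancellation in a free group and from the effect of conjugation on words for nonnegative matrices.
\end{abstract}

\section{Introduction}

Products of matrices describe the runs of linear loops, weighted automata and switched systems. Many questions about such systems come down to the following one.\\

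\noindent
{\bf Membership problem:} Given a finite set $F$ of square matrices and a matrix $M$, decide whether $M=G_1\cdots G_k$ for some $k\ge1$ and $G_1,\dots,G_k\in F$.\\

\noindent
The case $M=I$ is the {\sl Identity problem}, and the case $M=0$ is the {\sl Mortality problem}. In this paper we determine the status of the membership problem for nonsingular $2\times2$ matrices over all subrings of $\Q$.

For integer matrices, membership is undecidable in dimension six \cite{Markov}, mortality in dimension three \cite{Paterson}, and the identity problem in dimension four \cite{BP}. The usual encodings of pairs of words do not exist in dimension two \cite{CHK}, and the results there were for a long time all positive. Choffrut and Karhum\"aki \cite{CK} proved decidability in $\GL(2,\Z)$. Potapov and Semukhin \cite{PS} extended this to all nonsingular integer matrices, with an EXPSPACE algorithm. The work of Diekert, Potapov and Semukhin \cite{DPS} on flat rational subsets lowers the bound to EXPTIME. Bell, Hirvensalo and Potapov \cite{BHP} showed that the case of $\GL(2,\Z)$ is NP-complete. So the problem solved in \cite{PS} was known to lie between NP and EXPTIME.

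Much less was known when denominators are allowed; see the survey \cite{Dong}. It is shown in \cite{DPS} that a finitely generated group between $\GL(2,\Z)$ and $\GL(2,\Q)$ either is $\GL(2,\Z)\times\Z^k$, where membership in rational subsets is decidable, or contains a Baumslag--Solitar group $\mathrm{BS}(1,q)$. The second case was left open, although $\mathrm{BS}(1,q)$ itself has decidable membership in rational subsets \cite{CCZ}.

Very recently Quartz, Shevchenko, De~Sterck and Liu \cite{QSDL} proved that mortality is undecidable for $2\times2$ integer matrices. This is the work closest to ours. They show, for a large prime $p$, that one cannot decide whether a product of certain integer matrices of determinant $\pm p$ maps one rational line to another. The stabilizer of such a line in $\GL(2,\Z[1/p])$ is finitely generated, so their theorem implies that membership in \emph{rational subsets} of that group is undecidable. It does not give undecidability for semigroups of nonsingular matrices: for their nonsingular generators, membership is decidable by \cite{PS}.

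We prove that the problem of \cite{PS} is PSPACE-complete, and that inverting any one prime makes it undecidable, even for the target $I$ and generators of determinant one. In particular, the membership and identity problems are undecidable in $\SL(2,\Q)$ and $\GL(2,\Q)$.

Several ingredients come from earlier work. We detect errors as in \cite{QSDL}: removing a wrong $p$-adic digit puts $p$ into the denominator, and later removals cannot take it out. The computation being checked is different, and we must also force the whole matrix rather than the image of one line. Comparing a word with a shift of itself is a known source of undecidability \cite{ESS}. Encoding the states of an automaton by conjugating elements is an idea used by Lohrey and Steinberg \cite{LS}. The upper bound combines the cosets of \cite{PS,DPS} with the saturation method of Benois \cite{Benois}.

\section{Preliminaries}

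We write $\la F\ra$ for the set of nonempty products of matrices from $F$, and $F^*=\la F\ra\cup\{I\}$. For nonsingular generators, $M\in\la F\ra$ if and only if $G^{-1}M\in F^*$ for some $G\in F$. Hence our results do not depend on whether the empty product is allowed. Integers are written in binary, and $\N$ contains $0$. Put
\[
U(x)=\mat1x01,\qquad L(x)=\mat10x1,\qquad S=\mat0{-1}10 .
\]
We use the Euclidean norm for vectors and the Frobenius norm for matrices.

For a prime $p$, let $v$ be the $p$-adic valuation on $\Q_p$ and let $\Z_p=\{z: v(z)\ge0\}$. A matrix $g=(g_{ij})$ acts on $\Q_p\cup\{\infty\}$ by $z\mapsto (g_{11}z+g_{12})/(g_{21}z+g_{22})$. A matrix of determinant one is determined by its action up to sign.

Every matrix in $\SL(2,\Z)$ with nonnegative entries is a unique word in the letters $U(1)$ and $L(1)$. A \emph{run} of this word is a maximal block of equal letters. A run of length $k$ forces an entry of size at least $k$.

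We use two published results.

\begin{theorem}[Sanov \cite{Sanov}]\label{thm:sanov}
The matrices $U(2)$ and $L(2)$ freely generate a group $\Gamma$. It consists of the matrices in $\SL(2,\Z)$ whose off-diagonal entries are even and whose diagonal entries are $1$ modulo $4$. In particular, $\Gamma$ has finite index in $\GL(2,\Z)$.
\end{theorem}

\begin{theorem}[Bell, Hirvensalo and Potapov \cite{BHP}]\label{thm:bhp}
The membership problem for finitely generated subsemigroups of $\GL(2,\Z)$, with entries in binary, is in NP.
\end{theorem}

\section{Main result}

\begin{theorem}\label{thm:main}
Let $R$ be a subring of $\Q$, and consider the membership problem for nonsingular matrices from $R^{2\times2}$.
\begin{enumerate}[(i)]
\item If $R\neq\Z$, the problem is undecidable. More precisely, for every prime $p$ there is no algorithm that decides for a finite set $F\subseteq\SL(2,\Z[1/p])$ whether $I\in\la F\ra$.
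\item If $R=\Z$, the problem is PSPACE-complete. It is PSPACE-hard even if only one generator lies outside $\SL(2,\Z)$.
\end{enumerate}
\end{theorem}

{\it Proof sketch.} A subring other than $\Z$ contains $\Z[1/p]$ for some $p$, so the second claim in (i) implies the first. In Section~\ref{sec:series} we show that a tiling problem has a solution if and only if, for some polynomial $X$ of a simple shape, the power series $-1/X$ begins with a word of a given regular language. In Section~\ref{sec:identity} we build a graph labelled by matrices. Its paths write the digits of $X$, take the reciprocal and check its digits. After a successful check the path can be closed up so that its label is $I$. If no check can succeed, the valuation of a moving point shows that no product of the resulting generators even fixes $\infty$.

For (ii), Section~\ref{sec:upper} reduces membership to the cancellation of polynomially many reduced words, each read by an automaton of exponential size. Section~\ref{sec:lower} simulates a space-bounded machine by a counter modulo $N$. Its tests are enforced by an equation $ADB=D$, where $D=\diag(N,1)$. The Appendix turns this equation into an instance of semigroup membership.\qed

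\medskip
{\it Remark.} Theorem~\ref{thm:bhp} is used only for the upper bound in (ii). Our proof of (i) needs generators whose inverses are not available, so it says nothing about membership in finitely generated sub\emph{groups} of $\GL(2,\Q)$.

\subsection{Tilings and reciprocals of polynomials}\label{sec:series}

A \emph{tiling instance} consists of a finite alphabet $\Theta$, a relation $V\subseteq\Theta\times\Theta$ and a regular language $\K$ over $\Theta\cup\{\#\}$. A \emph{solution} is a sequence of rows $r_1,\dots,r_s\in\Theta^n$, for some $s,n\ge1$, such that $r_1\#\cdots r_s\#\in\K$ and $(b,a)\in V$ whenever $b$ and $a$ occupy the same place in $r_j$ and $r_{j+1}$, respectively.

The existence of a solution is undecidable. Indeed, given a Turing machine, let a row have two tracks. Let $\K$ say that in each row the second track is the configuration that follows the first, that $r_1$ starts from the initial configuration padded with blanks, and that $r_s$ reaches a halting configuration. Let $V$ say that the second track of a row is the first track of the next. A solution exists if and only if the machine halts.

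We tag letters by the number of their row modulo $3$. Thus $\Theta$ is a disjoint union $\Theta_0\cup\Theta_1\cup\Theta_2$, and $V\subseteq\bigcup_j\Theta_j\times\Theta_{j+1}$ with indices modulo $3$. We may assume that $\K\ne\emptyset$ and that all its words have the form $r_1\#\cdots r_s\#$ with $s\ge1$ and $r_j\in\Theta_j^+$. Finally, we identify the letters of $\Theta$ with distinct powers of $5$.

Let $C$ be the set of all numbers of the following forms, where $a,b,c\in\Theta$:
\[
a;\qquad a-2b\ \text{ with }(b,a)\in V;\qquad a-2b+c\ \text{ with }(c,b),(b,a)\in V .
\]
An integer has a unique expansion in base $5$ with digits $-2,\dots,2$. Hence $0\notin C$, and
\begin{equation}\label{eq:decode}
a\in\Theta_{j+1},\ \ b\in\Theta_j,\ \ c\in\Theta_{j-1}\cup\{0\},\ \ a-2b+c\in C\cup\{0\}\quad\Longrightarrow\quad (b,a)\in V,
\end{equation}
because the digit $-2$ identifies $b$ and the tags distinguish $a$ from $c$.

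For a row $r=a_1\dots a_n$ over $\Theta\cup\{0\}$, let $\enc(r)$ be the word $1\,a_1\,0\ \ 0\,a_2\,0\ \cdots\ 0\,a_n\,0$ of length $3n$. Its letters are integers. Let $\RR$ be the regular language of all words
\[
\enc(0^{n_1})\cdots\enc(0^{n_h})\,\enc(r_1)\cdots\enc(r_s)\,1,
\]
where $h,n_1,\dots,n_h\ge1$ and $r_1\#\cdots r_s\#\in\K$. Positions in words are numbered from $0$.

\begin{definition}
A \emph{guess} is a polynomial $X\in\Z[x]$ that equals $-1$ or $-1+x^t+H$. Here $t$ is a positive multiple of $3$, and every nonzero term $H_ix^i$ of $H$ has $i>t$, $i\equiv1\pmod3$ and $H_i\in C$. We write $-1/X=\sum_{i\ge0}z_ix^i\in\Z[[x]]$.
\end{definition}

Let $\mu$ be the largest absolute value of an element of $\Theta\cup C$, and put $\beta=4\mu^2$.

\begin{lemma}\label{lem:series}
\leavevmode
\begin{enumerate}[(1)]
\item If $X$ is a guess and $z_0\dots z_{i-1}$ is a prefix of a word in $\RR$, then $|z_i|\le\beta$.
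\item If $z_0\dots z_{\ell-1}\in\RR$ for some guess $X$ and some $\ell$, then the instance has a solution.
\item If the instance has a solution, then there is such a guess with $H\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $X=-1$ the series is $1$, so (1) holds and no prefix lies in $\RR$. Otherwise put $P=1-x^t$ and $Y=H/P^2=\sum Y_ix^i$. Let $\lambda$ be the least exponent in $H$, with $\lambda=\infty$ if $H=0$. Then
\begin{equation}\label{eq:expand}
-\frac1X=\frac1{P-H}\equiv\frac1P+Y+H_\lambda^2x^{2\lambda}\pmod{x^{2\lambda+1}},
\end{equation}
where for $H=0$ this means $-1/X=1/P$. The exponents in the three summands are $0$, $1$ and $2$ modulo $3$, respectively. Moreover, with $Y_i=0$ for $i<0$,
\begin{equation}\label{eq:rec}
Y_i-2Y_{i-t}+Y_{i-2t}=H_i\in C\cup\{0\}.
\end{equation}

(1) Words in $\RR$ have zeros at all positions that are $2$ modulo $3$. Since $z_{2\lambda}\ne0$, we get $i\le2\lambda$. If $i\not\equiv1\pmod 3$, then $z_i$ is $0$, $1$ or $H_\lambda^2$. If $i\equiv1\pmod3$, then \eqref{eq:rec} gives $|z_i|\le4\mu$.

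(2) As before, $\ell\le2\lambda$. By \eqref{eq:expand}, the rows of the word begin exactly at the multiples of $t$, so they all have $t/3$ cells. The cells hold the coefficients of $Y$. Now \eqref{eq:rec} and \eqref{eq:decode} show that $r_1,\dots,r_s$ is a solution.

(3) Let $r_1,\dots,r_s\in\Theta^n$ be a solution and put $t=3n$. Consider the word
\[
w=\enc(0^n)^s\enc(r_1)\cdots\enc(r_s)\,1\in\RR
\]
of length $2st+1$. Let $Y'=\sum_{i\equiv1\,(3)}w_ix^i$, and let $H$ consist of the terms of $P^2Y'$ of degree less than $2st$. The nonzero coefficients of $H$ lie in $C$, and $\lambda=st+1>t$. So $X=-1+x^t+H$ is a guess. Since $Y\equiv Y'\pmod{x^{2st}}$ and $2st<2\lambda$, formula \eqref{eq:expand} gives $z_0\dots z_{2st}=w$.
\end{proof}

\subsection{Undecidability of the identity problem in $\SL(2,\Z[1/p])$}\label{sec:identity}

Fix a prime $p$ and a tiling instance. Choose an even $\tau>0$ with $p^\tau>2\beta$, and put
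\[
e=4\tau,\qquad T=p^e,\qquad \Delta=\{c\in\Z:|c|\le2T^3\}.
\]
For $n\in\Z$ and $j\ge1$, let $[n,j]=U(n)\diag(T^{j/2},T^{-j/2})\in\SL(2,\Z[1/p])$. This matrix acts by $z\mapsto T^jz+n$. We say that $[c,1]$ \emph{pushes} the digit $c$ and that $[c,1]^{-1}$ \emph{pops} it. Pushing $c_{j-1},\dots,c_0$ in this order gives $[\sum c_iT^i,j]$, and popping $c_0,\dots,c_{j-1}$ gives the inverse. Every integer of absolute value at most $2T^{j+2}$ equals $\sum_{i<j}c_iT^i$ for some $c_i\in\Delta$.

We will also need the matrix
\[
\gamma=U(\alpha)\,S\,U(-\alpha),\qquad\text{where }\alpha=p^{-\tau-e}.
\]
It satisfies $\gamma^2=-I$ and acts by $y\mapsto\alpha-1/(y-\alpha)$. Thus $v(\gamma(y))=-\tau-e$ for all $y\in\Z_p$.

\medskip
{\bf Construction of the graph $\G$.} The edges of $\G$ are labelled by matrices from $\SL(2,\Z[1/p])$. In this section the first edge of a path acts first, so a path with edge labels $g_1,\dots,g_k$ has label $g_k\cdots g_1$. The graph has three parts.

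\begin{itemize}
\item The \emph{writer} has vertices $a_r,b_r$ for $r\in\Z/3\Z$. Its edges $a_r\to a_{r-1}$ and $b_r\to b_{r-1}$ push $0$. For each $c\in C$ it has an edge $a_1\to a_0$ that pushes $c$. It also has an edge $a_0\to b_2$ that pushes $1$.
\item The \emph{reader} is a finite automaton for $\RR$ with one initial state and no $\varepsilon$-transitions, in which every state lies on an accepting path. A transition that reads $d$ is labelled by the matrix that pops $d$.
\item There are three \emph{free} vertices $f_0,f_1,f_2$. Each has a loop that pops $c$, for every $c\in\Delta$.
\end{itemize}
The parts are joined by the following edges.
\begin{center}
\begin{tabular}{lll}
from & to & label\\ \hline
$f_0$ & $a_1$ & $[0,1]\,S$\\
$b_0$ & the initial state of the reader & $S\,[-1,1]$\\
each accepting state of the reader & $f_1$ & $[c,1]^{-1}$, for each $c\in\Delta$\\
$f_1$ & $f_2$ & $[-1,1]^{-1}S$\\
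$f_2$ & $f_0$ & $\gamma S$
\end{tabular}
\end{center}
Take any path inside the writer that ends at $b_0$, and follow it by the edge that leaves the writer. The digits pushed, including the final $-1$, are the coefficients of a guess from the highest to the lowest. Conversely, every guess $X$ with $H\ne0$ is written in this way by a path from $a_1$ whose first digit is the leading coefficient of $X$.

\begin{proposition}\label{prop:yes}
If the instance has a solution, then some nonempty closed path in $\G$ has label $I$.
\end{proposition}

\begin{proof}
Take the guess and the word $z_0\dots z_{\ell-1}\in\RR$ given by Lemma~\ref{lem:series}(3). Let $k$ be the degree of the guess plus two. From now on $X$ denotes the value of the guess at $x=T$. The coefficients are at most $\beta<T/4$ in absolute value, so $T^{k-2}/2\le|X|\le T^{k-1}$. Also $X\equiv-1\pmod T$. Choose $m>\ell$ with $T^m\equiv1\pmod X$, and put
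\[
A=\frac{T^m-1}{X},\qquad B=-T^kA .
\]
Then $|A|\le T^m$, $|B|\le2T^{m+2}$ and $A\equiv-1/X\equiv\sum_{i<\ell}z_iT^i\pmod{T^\ell}$.

We describe a closed path at $f_0$. It first pops $m$ digits that represent $B$. It enters the writer and pushes the $k$ digits of $X$, the first of which is the zero on the entering edge. Next it pops $z_0,\dots,z_{\ell-1}$ in the reader. On the way to $f_1$ and at $f_1$ it pops $m-\ell$ digits that represent the integer $(A-\sum_{i<\ell}z_iT^i)/T^\ell$. On the way to $f_2$ and at $f_2$ it pops the $k$ digits of $X$, beginning with $-1$. Then it returns to $f_0$. The bounds above show that all the required digits are available. With $\Phi=S[X,k]S$, the label of this path is
\[
\gamma\,S[X,k]^{-1}S\,[A,m]^{-1}\,S[X,k]S\,[B,m]^{-1}=\gamma\,\Phi^{-1}[A,m]^{-1}\Phi\,[B,m]^{-1}.
\]
The map $[A,m]^{-1}$ fixes $-1/X$ and multiplies $1/(z+1/X)$ by $T^m$. A direct computation gives
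\[
\frac1{\Phi(y)+1/X}=X-\frac{X^2y}{T^k}.
\]
So $\Phi^{-1}[A,m]^{-1}\Phi$ sends $y$ to the point $y'$ with $X-X^2y'/T^k=T^m(X-X^2y/T^k)$, that is, to $T^my+B$. Hence the label of the path is $\pm\gamma$. Going round four times gives $I$.
\end{proof}

For a vertex $i$, put $\sigma_i=\tau$ if $i$ belongs to the writer and $\sigma_i=-\tau$ otherwise. Let $\Omega_i=\{z\in\Q_p:v(z)=\sigma_i\}$. Since $\tau$ is only a quarter of the length $e$ of a digit, a perturbation of valuation $\tau$ cannot be mistaken for a digit of the reader. This is the idea behind the next proof.

\begin{proposition}\label{prop:no}
Suppose the instance has no solution. If $g$ is the label of a nonempty path in $\G$ from $i$ to $j$, then $g(\Omega_i)\cap\Omega_j=\emptyset$.
\end{proposition}

\begin{proof}
Call $\xi\in\Q_p$ \emph{marked} if $v(\xi)\in\tau+e\N$. Call a point $z$ \emph{admissible} at a vertex $i$ in each of the following cases.
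\begin{enumerate}[(a)]
\item The vertex $i$ is in the writer, and $z=n+\xi$ with $\xi$ marked. Here $n=\sum c_hT^h$ is the number pushed along some path inside the writer that ends at $i$. The path may be empty, and then $n=0$.
\item The vertex $i$ is in the reader, and $z=\sum_{h\ge\ell}z_hT^{h-\ell}+\xi$ with $\xi$ marked. Here the $z_h$ come from a guess, and $z_0\dots z_{\ell-1}$ leads from the initial state to $i$.
\item The vertex $i$ is not in the writer and $v(z)\le-\tau$. If $i=f_0$, then also $v(z)\equiv-\tau\pmod e$.
\end{enumerate}
Every point of $\Omega_i$ is admissible at $i$. So it suffices to show that an edge $i\to j$ takes an admissible point $z$ to an admissible point $z'\notin\Omega_j$. We will use that a nonzero integer of absolute value at most $2\beta$ has valuation less than $\tau$.

\emph{Case (a).} Here $z\in\Z_p$. An edge inside the writer gives $z'=Tz+c$, again of type (a). We have $v(z')<\tau$ if $c\ne0$, and $v(z')\ge e$ if $c=0$. The edge that leaves the writer gives $z'=-1/(X+T\xi)$, where $X=Tn-1$ is the value of a guess at $T$. As $X$ is a unit of $\Z_p$, the difference $z'+1/X$ has the same valuation as $T\xi$. So $z'$ is of type (b) with $\ell=0$, and $v(z')=0$.

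\emph{Case (b).} By Lemma~\ref{lem:series}(2), the state $i$ is not accepting. So the edge is a transition of the reader, and it pops a digit $d$ with $|d|\le\beta$. By Lemma~\ref{lem:series}(1), $|z_\ell|\le\beta$. We have
\[
z-d\equiv(z_\ell-d)+\xi\pmod{T\Z_p}.
\]
If $z_\ell\ne d$ or $v(\xi)=\tau$, then $v(z-d)\le\tau$. In this case $v(z')\le\tau-e<-\tau$, and $z'$ is of type (c). Otherwise $z_\ell=d$ and $\xi/T$ is marked, so $z'$ is of type (b) and lies in $\Z_p$.

\emph{Case (c).} Popping any integer digit lowers $v(z)$ by exactly $e$. The result is of type (c) and has valuation less than $-\tau$. Three edges remain, and each begins by applying $S$, where $v(S(z))=-v(z)\ge\tau$. The edge $f_1\to f_2$ gives $z'=(S(z)+1)/T$, so $v(z')=-e$. The edge $f_2\to f_0$ gives $v(z')=-\tau-e$. In both cases $z'$ is of type (c) and lies outside $\Omega_j$. Finally, the edge $f_0\to a_1$ gives $z'=T\,S(z)$. This point is marked and $v(z')>\tau$, so it is of type (a) with $n=0$ and lies outside $\Omega_j$.
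\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Number the vertices of $\G$ by positive integers. Let $E$ be the complement of $\Z_p$ in $\Q_p\cup\{\infty\}$. Since $\sigma_i$ is even, some $Q_i\in\SL(2,\Z[1/p])$ acts by $z\mapsto p^{\sigma_i}(1-1/z)$. It maps $E$ into $\Omega_i$. Let $F$ consist of the matrices
\[
U(p^{-j})\,Q_j^{-1}gQ_i\,U(-p^{-i}),
\]
one for each edge $i\to j$ with label $g$. The set $F$ is computable from the instance. If the instance has a solution, then $I\in\la F\ra$ by Proposition~\ref{prop:yes}, because the extra factors telescope along a closed path.

Suppose there is no solution. Split any nonempty product of generators into maximal blocks that follow paths of $\G$. The product takes the form
\[
U(u_r)\,h_r\,U(u_{r-1})\cdots U(u_1)\,h_1\,U(u_0),\qquad r\ge1.
\]
Each $h_k$ equals $Q_j^{-1}gQ_i$, where $g$ labels a nonempty path from $i$ to $j$. By Proposition~\ref{prop:no}, $h_k$ maps $E$ into $\Z_p$. Each of $u_1,\dots,u_{r-1}$ equals $p^{-j}-p^{-i}$ for some $i\ne j$, so the corresponding translation maps $\Z_p$ into $E$. Now $U(u_0)$ fixes $\infty\in E$, and hence the product sends $\infty$ into $u_r+\Z_p$. Therefore it is not $I$.
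\end{proof}

Part (3) of the next corollary settles the case left open in \cite{DPS}.

\begin{corollary}
Let $p$ be any prime.
\begin{enumerate}[(1)]
\item It is undecidable whether $\la F\ra$ is a group, for finite $F\subseteq\SL(2,\Z[1/p])$.
\item The identity problem is undecidable for sets that consist of nonsingular integer $2\times2$ matrices and the single scalar matrix $p^{-1}I$.
\item If $G$ is a group with $\GL(2,\Z)\le G\le\GL(2,\Q)$ and $G\not\subseteq\Q^\times\cdot\GL(2,\Z)$, then the identity problem is undecidable in $G$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) We have $I\in\la F\ra$ if and only if $\la F'\ra$ is a group for some nonempty $F'\subseteq F$.

(2) Given $F\subseteq\SL(2,\Z[1/p])$, multiply its elements by a power of $p$ to make them integral, and add $p^{-1}I$. The nonempty products of determinant one are exactly the elements of $\la F\ra$.

(3) By the Smith normal form, $G$ contains a scalar multiple of $\diag(n,1)$ for some integer $n\ge2$. Conjugating $U(1)$ by its powers, and then by $S$, shows that $G$ contains $U(x)$ and $L(x)$ for all $x\in\Z[1/n]$. This ring is Euclidean, so $G$ contains $\SL(2,\Z[1/n])$.
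\end{proof}

\subsection{Integer matrices: the upper bound}\label{sec:upper}

We write elements of $\Gamma$ as reduced words in the four letters $U(\pm2)$, $L(\pm2)$.

\begin{lemma}\label{lem:norm}
The norms of the successive prefixes of a reduced word are strictly increasing.
\end{lemma}

\begin{proof}
Let $g\in\Gamma$ have columns $c_1,c_2$. Right multiplication by the four letters changes $\|g\|^2$ by $4(\|c_1\|^2\pm c_1\cdot c_2)$ and $4(\|c_2\|^2\pm c_1\cdot c_2)$. Since $|c_1\cdot c_2|<\|c_1\|\|c_2\|$, at most one of these four numbers is nonpositive. None is if $g=I$. Otherwise, by induction, the nonpositive one belongs to the letter that cancels the last letter of $g$.
\end{proof}

Thus the prefixes of the reduced word of $g$ have norm at most $\|g\|$. We can run through them in polynomial space, by repeatedly removing the unique letter that lowers the norm.

\begin{proposition}\label{prop:upper}
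The membership problem for nonsingular matrices from $\Z^{2\times2}$ is in PSPACE.
\end{proposition}

\begin{proof}
We decide whether $M\in F^*$. We may assume that $I\in F$. Put $N=|\det M|$ and $F_0=F\cap\GL(2,\Z)$. By the Hermite normal form and Theorem~\ref{thm:sanov}, there is an absolute constant $c\ge2$ with the following property. Every integer matrix with $1\le|\det|\le N$ has the form $gH$, where $g\in\Gamma$ and $\|H\|\le cN$. Let $\HH$ consist of $M$ and all integer matrices $H$ with $1\le|\det H|\le N$ and $\|H\|\le cN$.

{\bf Construction of the automaton $\A$.} The elements of $\HH$ are states. Whenever $H,H'\in\HH$, $G\in F$ and $HGH'^{-1}\in\Gamma$, we add a \emph{segment} from $H$ to $H'$. This is a path through new states that spells the reduced word of $HGH'^{-1}$, or an $\varepsilon$-transition if that word is empty. A new state is named by $H,G,H'$ and the value of a prefix. So states have names of polynomial size, and transitions can be recognized in polynomial space.

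For $H,H'\in\HH$, the values of the paths from $H$ to $H'$ are exactly the elements of $\Gamma\cap HF^*H'^{-1}$. One inclusion is clear. For the other, let $HG_1\cdots G_k\in\Gamma H'$, where we may take $k\ge1$. Every partial product has determinant at most $N$ in absolute value, so it lies in $\Gamma\HH$. Choosing a representative in $\HH$ for each gives the path. In particular, $M\in F^*$ if and only if some path from $I$ to $M$ has value $I$.

Call a path \emph{unimodular} if it stays on segments with $G\in F_0$. The same argument shows that the unimodular paths from $H$ to $H'$ have the values $\Gamma\cap HF_0^*H'^{-1}$. Obtain $\A'$ from $\A$ by adding an $\varepsilon$-transition $s\to s'$ whenever $s\ne s'$ and some unimodular path from $s$ to $s'$ has value $I$. This does not change the values of paths between any two states.

The new transitions can be recognized in polynomial space. Indeed, segments spell reduced words, so such a path must visit $\HH$. It runs from $s$ to the end $H$ of its segment, with some value $g$. It finishes by running from the start $H'$ of the segment of $s'$ to $s'$, with some value $g'$. If $s\in\HH$ we take $H=s$ and $g=I$, and similarly for $s'$. Provided these two pieces are unimodular, the path exists if and only if $H^{-1}g^{-1}g'^{-1}H'\in F_0^*$. Theorem~\ref{thm:bhp} decides this.

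{\bf The algorithm.} Let $r=2\lfloor\log_2N\rfloor+1$. Guess an even $\ell\le r^2+2$, states $s_0=I,s_1,\dots,s_\ell=M$, and a noncrossing perfect matching of $\{1,\dots,\ell\}$. For each matched pair $\{i,j\}$, check that for some word $w$ the automaton $\A'$ has a path from $s_{i-1}$ to $s_i$ spelling $w$, and a path from $s_{j-1}$ to $s_j$ spelling $w^{-1}$. To do so, guess $w$ letter by letter, following the first path forwards and the second backwards. This takes polynomial space. If all checks succeed, the concatenated path has value $I$, and so $M\in F^*$.

Conversely, let $M\in F^*$, and take a path in $\A$ from $I$ to $M$ with value $I$. At most $\log_2N$ of its segments have $G\notin F_0$. Each unimodular piece before, between or after them can be replaced by a path in $\A'$ that spells its reduced word. So $\A'$ has a path from $I$ to $M$ spelling a product $w_1\cdots w_r=I$ of reduced words, some possibly empty.

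A free reduction of this product gives a noncrossing matching of its letters. No two letters of the same $w_i$ are matched, since an innermost such pair would be adjacent. As the matching is noncrossing, the letters of $w_i$ that are matched into $w_j$ form a factor of $w_i$. This cuts the product into at most $r^2$ factors, paired without crossings into mutually inverse words. If the product is the empty word, take two empty factors. Hence the algorithm accepts, and Savitch's theorem completes the proof.
\end{proof}

\subsection{Integer matrices: the lower bound and the equation $ADB=D$}\label{sec:lower}

Consider an integer $N\ge3$ and a directed graph with weights in $\{N,\dots,2N-1\}$. The graph has a start vertex and a different end vertex, and no edge leaves the end vertex. For a path from start to end with weights $k_1,\dots,k_\ell$, put $b_i=k_1+\dots+k_i$. The path is \emph{good} if $N$ divides $b_\ell$ and $\gcd(b_i,N)=1$ for $1\le i<\ell$.

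\begin{lemma}\label{lem:good}
It is PSPACE-hard to decide whether a good path exists.
\end{lemma}

\begin{proof}
It is PSPACE-hard to decide whether a given Turing machine with tape alphabet $\{1,2\}$ accepts a given word of length $n$ using only its $n$ cells. We may assume that the machine fills the tape with ones before accepting. Let $N=p_1\cdots p_n$ be the product of the first $n$ odd primes. We store cell $j$ in the residue of $b_i$ modulo $p_j$. The Chinese remainder theorem lets an edge add any chosen amounts to these residues.

The vertices record the state and the head position. The first edge loads the input. Suppose a transition reads $x$ and writes $x'$ in cell $j$, and put $\bar x=3-x$. It is simulated by two consecutive edges through a new vertex. They add $-\bar x$ and $x'-x+\bar x$ modulo $p_j$, and $0$ modulo the other primes. The sum after the first edge is coprime to $N$ exactly when the cell held $x$. From each accepting vertex, an edge that adds $-1$ modulo $N$ leads to the end vertex. Good paths then correspond to accepting computations.
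\end{proof}

Let $m$ be a power of two with $2N<m\le4N$, and let $D=\diag(N,1)$. To a path from start to end we assign the matrix
\[
A=U(k_1)L(Nm)\,U(k_2)L(Nm)\cdots U(k_{\ell-1})L(Nm)\,U(k_\ell).
\]

\begin{lemma}\label{lem:runs}
The path is good if and only if $D^{-1}AD$ is a nonnegative integer matrix whose word has no run longer than $2m$.
\end{lemma}

\begin{proof}
Write $b_i/N=n_i+y_i$ with $n_i\in\Z$ and $0\le y_i<1$. Then $n_1=1$ and $n_{i+1}-n_i\in\{1,2\}$. Put $W(y)=U(y)L(N^2m)U(-y)$. We have
\[
D^{-1}AD=U(1)\,\prod_{i=1}^{\ell-1}\bigl(W(y_i)\,U(n_{i+1}-n_i)\bigr)\cdot U(y_\ell).
\]
Fix $i<\ell$. Let $d=\gcd(b_i,N)$, and write $y_i=r/s$ in lowest terms, so that $s=N/d$. Choose integers $r',s'$ with $r's-rs'=1$ and $0\le s'<s$. Put
\[
Z=\mat{r'}{r}{s'}{s},\qquad Z'=L(1)Z^{-1}U(1)=\mat{s}{s-r}{s-s'}{s-r+r'-s'}.
\]
Both matrices have determinant one and entries between $0$ and $N$. All entries of $Z'$ are positive, so its word contains both letters. The matrices $W(y_i)$ and $ZL(d^2m)Z^{-1}$ both equal $I+d^2m\,(r,s)^{\top}(s,-r)$. Hence
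\[
W(y_i)\,U(1)=Z\,L(d^2m-1)\,Z'.
\]
It follows that $D^{-1}AD$ is integral exactly when $y_\ell=0$, and in that case these formulas spell out its word. If some $d$ is at least $2$, the word has a run of length at least $4m-1>2m$. If every $d$ is $1$, the runs of $U(1)$ have length at most $2N+1$, and those of $L(1)$ have length at most $m-1+2N$. Both numbers are at most $2m$.
\end{proof}

{\bf Construction of the automaton $\mathcal B$.} The transitions of $\mathcal B$ carry matrices, which are multiplied from left to right along a path. Begin with the weighted graph, whose start vertex is the initial state. Label an edge of weight $k$ by $U(k)$ if it enters the end vertex, and by $U(k)L(Nm)$ otherwise.

Add two states $q,q'$. Join $q$ to $q'$ by a chain whose first step is labelled $U(-1)$. Its later steps offer the two labels $I$ and $U(-2^j)$, for $j=0,1,\dots,\log_2m$. The chain thus produces exactly the matrices $U(-k)$ with $1\le k\le2m$. Join $q'$ to $q$ by the same kind of chain with $L$ in place of $U$. Finally, add a transition labelled $D$ from the end vertex to a new state. Add transitions labelled $I$ from that state to $q$ and $q'$, and from $q$ and $q'$ to a new final state.

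The labels of accepting paths are the products $ADB$, where $A$ comes from a path from start to end and $B^{-1}$ is a nonnegative word with no run longer than $2m$. By Lemma~\ref{lem:runs}, the automaton $\mathcal B$ accepts $D$ if and only if a good path exists.

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
The upper bound is Proposition~\ref{prop:upper}. For the lower bound, note that the label of every path in $\mathcal B$ has the form $h$, $h'^{-1}$ or $hDh'^{-1}$, where $h,h'$ are nonnegative words with no run longer than $Nm$. By Lemma~\ref{lem:shallow} of the Appendix, all these labels satisfy $\|g\|\le K\max(1,|g_{21}|)$, where $K$ is polynomial in $N$. The label of a nonempty closed path is a word containing both letters, or the inverse of such a word, so it has $g_{21}\ne0$.

Lemma~\ref{lem:states} of the Appendix therefore turns the question whether $\mathcal B$ accepts $D$ into an instance of the membership problem, in polynomial time. Only the generator made from the transition labelled $D$ lies outside $\SL(2,\Z)$. Now apply Lemma~\ref{lem:good}.
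\end{proof}

\section{Appendix}

\subsection{Products of words with short runs}

\begin{lemma}\label{lem:shallow}
Let $h,h'$ be nonnegative words with no run longer than $k$, and let $D=\diag(N,1)$. Put $\rho_0=(N+1)(2(k+2)^2+1)$. Then each $g\in\{h,\,h'^{-1},\,hDh'^{-1}\}$ satisfies
\[
\|g\|\le5\rho_0^2N^2\max(1,|g_{21}|).
\]
\end{lemma}

\begin{proof}
For a nonsingular integer matrix $g$, let $\rho(g)$ be the least number such that
\[
\|g\|\le\rho(g)\,\|u\|\,\|gu\|\qquad\text{for all nonzero }u\in\Z^2.
\]
Clearly $\rho(g)\le\|g\|$, and $\rho(g^{-1})=\rho(g)$ for $g\in\SL(2,\Z)$.

\emph{Step 1: $\rho(fg)\le\rho(g)+|\det g|\,\rho(f)$.} Fix $u$, and put $w=gu$ and $w'=Sw$. Since $ww^\top+w'w'^\top=\|w\|^2I$, we have
\[
\|w\|^2fg=(fw)(w^\top g)+(fw')(w'^\top g).
\]
Also $w'^\top g=\det(g)\,(Su)^\top$. Therefore
\[
\|fg\|\le\frac{\|fw\|\,\|g\|}{\|w\|}+\frac{|\det g|\,\|f\|\,\|u\|}{\|w\|}\le\bigl(\rho(g)+|\det g|\,\rho(f)\bigr)\|u\|\,\|fw\| .
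\]

\emph{Step 2: $\rho(h)\le2(k+2)^2$.} Suppose $h=h_0U(j)$ with $1\le j\le k$, where $h_0$ is empty or ends in $L(1)$. The columns of $h_0$ satisfy $\|c_2\|\le\|c_1\|$, and those of $h$ are $c_1$ and $c_2+jc_1$. So both columns of $h$ have norm at least $\|h\|/(k+2)$. The same holds if $h$ ends in $L(1)$ or is empty. Hence $\|hw\|\ge\|h\|/(k+2)$ for nonzero $w\in\Z^2$ with $w_1w_2\ge0$. Conjugation by $\diag(1,-1)$ turns $h^{-1}$ into the reversed word. So likewise $\|h^{-1}w\|\ge\|h\|/(k+2)$ when $w_1w_2\le0$.

Now take a nonzero $u\in\Z^2$. The bound follows at once if $u_1u_2\ge0$ or $(hu)_1(hu)_2\le0$. Otherwise we can write $h=h_1ah_2$, with $a$ a letter, so that the product of the coordinates is nonpositive for $h_2u$ and nonnegative for $ah_2u$. Then $\|u\|\ge\|h_2\|/(k+2)$ and $\|hu\|\ge\|h_1\|/(k+2)$, while $\|h\|\le2\|h_1\|\|h_2\|$.

\emph{Step 3.} By Steps 1 and 2, each matrix $g$ in the lemma has $\rho(g)\le\rho_0$. Its determinant $n$ is $1$ or $N$. Apply the definition of $\rho$ to $u=(1,0)^\top$ and to $u=(g_{22},-g_{21})^\top$, and multiply. This gives
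\[
\|g\|^2\le\rho_0^2\,n\,(|g_{11}|+|g_{21}|)(|g_{21}|+|g_{22}|)\le\rho_0^2\,n\,\bigl(n+4|g_{21}|\,\|g\|\bigr),
\]
where we used $|g_{11}g_{22}|\le n+|g_{12}g_{21}|$. Divide by $\|g\|\ge1$.
\end{proof}

\subsection{Construction of the generators from an automaton}

\begin{lemma}\label{lem:states}
Let $\mathcal B$ be an automaton labelled by nonsingular integer $2\times2$ matrices, with one initial state $s$ and one final state $t\ne s$. Let $M$ be a nonsingular integer matrix and $K\ge\|M\|$ an integer. Suppose that the label $g$ of every nonempty path satisfies $\|g\|\le K\max(1,|g_{21}|)$, and that $g_{21}\ne0$ if the path is closed.

Then one can compute in polynomial time a set $F$ and a matrix $M'$, all integral and nonsingular, such that $\mathcal B$ accepts $M$ if and only if $M'\in\la F\ra$. There is one generator for each transition, and it has the same determinant as the label of that transition.
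\end{lemma}

\begin{proof}
Number the states $1,\dots,n$. Put $a_i=(4K)^i$, $Z_i=U(a_i)S$ and $g^{(ij)}=Z_i^{-1}gZ_j$. The lower left entry of $g^{(ij)}$ is
\[
a_ia_jg_{21}+a_ig_{22}-a_jg_{11}-g_{12}.
\]
Let $g$ label a nonempty path from $i$ to $j$, or let $(g,i,j)=(M,s,t)$. If $g_{21}\ne0$, the first term dominates, and the entry has absolute value at least $|g_{21}|$. If $g_{21}=0$, then $i\ne j$, $1\le|g_{11}|,|g_{22}|\le K$ and $|g_{12}|\le K$. The term with the larger of $a_i,a_j$ then dominates, and the entry is nonzero. So, with $J=K(a_n+1)^2$, every such matrix $h=g^{(ij)}$ satisfies
\begin{equation}\label{eq:corner}
h_{21}\ne0\qquad\text{and}\qquad\|h\|\le J\,|h_{21}|.
\end{equation}
Moreover, $\|M^{(st)}\|\le J$.

Let $F$ contain $U(8Ji)\,g^{(ij)}\,U(-8Jj)$ for each transition $i\to j$ with label $g$. Let $M'=U(8Js)\,M^{(st)}\,U(-8Jt)$. An accepting path with label $M$ gives a product equal to $M'$.

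Conversely, split a product equal to $M'$ into maximal blocks that follow paths. It becomes
\[
U(8Ji)\,G\,U(-8Jj),\qquad G=h_1U(k_1)h_2\cdots U(k_{r-1})h_r,
\]
where the $h_\nu$ satisfy \eqref{eq:corner} and $|k_\nu|\ge8J$.

We follow the first column $(x,y)^\top$ of $G$ as the factors are applied from the right. For $h_r$ we have $y\ne0$ and $|x|\le2J|y|$. Suppose this holds, and apply $U(k)$ with $|k|\ge8J$ and then a matrix $h$ that satisfies \eqref{eq:corner}. Put $\tilde x=x+ky$, so that $|\tilde x|\ge6J|y|$. The new column $(x',y')^\top$ satisfies
\[
|y'|\ge|h_{21}|\,(|\tilde x|-J|y|)\ge5J|y|,\qquad |x'|\le J|h_{21}|\,(|\tilde x|+|y|)\le2J|y'|.
\]
Thus $|G_{21}|\ge5J$ if $r\ge2$. But the outer factors do not change the lower left entry, so $G_{21}=M^{(st)}_{21}$, which is at most $J$ in absolute value. Hence $r=1$, and
\[
U(8J(i-s))\,h_1\,U(8J(t-j))=M^{(st)}.
\]
The matrices $h_1$ and $M^{(st)}$ have the same lower left entry $c\ne0$. Their upper left entries differ by $8J(i-s)c$, and their lower right entries by $8J(t-j)c$. By \eqref{eq:corner}, each difference is at most $2J|c|$ in absolute value. So $i=s$ and $j=t$, and the product follows an accepting path with label $M$.
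\end{proof}

\begin{thebibliography}{99}

\bibitem{BHP}
P.~C. Bell, M.~Hirvensalo, and I.~Potapov.
The membership problem for subsemigroups of $GL_2(\Z)$ is NP-complete.
{\em Inform. and Comput.}, 296:105132, 2024.

\bibitem{BP}
P.~C. Bell and I.~Potapov.
On the undecidability of the identity correspondence problem and its applications for word and matrix semigroups.
{\em Int. J. Found. Comput. Sci.}, 21(6):963--978, 2010.

\bibitem{Benois}
M.~Benois.
Parties rationnelles du groupe libre.
{\em C. R. Acad. Sci. Paris S\'er. A}, 269:1188--1190, 1969.

\bibitem{CCZ}
M.~Cadilhac, D.~Chistikov, and G.~Zetzsche.
Rational subsets of Baumslag--Solitar groups.
In {\em Proc. ICALP}, 2020.

\bibitem{CHK}
J.~Cassaigne, T.~Harju, and J.~Karhum\"aki.
On the undecidability of freeness of matrix semigroups.
{\em Int. J. Algebra Comput.}, 9:295--305, 1999.

\bibitem{CK}
C.~Choffrut and J.~Karhum\"aki.
Some decision problems on integer matrices.
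{\em RAIRO Theor. Inform. Appl.}, 39(1):125--131, 2005.

\bibitem{DPS}
V.~Diekert, I.~Potapov, and P.~Semukhin.
Decidability of membership problems for flat rational subsets of $\GL(2,\Q)$ and singular matrices.
{\em SIAM J. Comput.}, 2024. arXiv:1910.02302.

\bibitem{Dong}
R.~Dong.
Recent advances in algorithmic problems for semigroups.
arXiv:2309.10943, 2023.

\bibitem{ESS}
J.~Endrullis, J.~Shallit, and T.~Smith.
Undecidability and finite automata.
In {\em Proc. DLT}, 2017. arXiv:1702.01394.

\bibitem{LS}
M.~Lohrey and B.~Steinberg.
Submonoids and rational subsets of groups with infinitely many ends.
{\em J. Algebra}, 324:970--983, 2010.

\bibitem{Markov}
A.~Markov.
On certain insoluble problems concerning matrices.
{\em Doklady Akad. Nauk SSSR}, 57(6):539--542, 1947.

\bibitem{Paterson}
M.~S. Paterson.
Unsolvability in $3\times3$ matrices.
{\em Stud. Appl. Math.}, 49:105--107, 1970.

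\bibitem{PS}
I.~Potapov and P.~Semukhin.
Decidability of the membership problem for $2\times2$ integer matrices.
In {\em Proc. SODA}, 2017. arXiv:1604.02303.

\bibitem{QSDL}
T.~Quartz, I.~O. Shevchenko, H.~De~Sterck, and J.~Liu.
Mortality is undecidable for $2\times2$ integer matrices.
arXiv:2611.06562, 2026.

\bibitem{Sanov}
I.~N. Sanov.
A property of a representation of a free group.
{\em Doklady Akad. Nauk SSSR}, 57:657--659, 1947.

\end{thebibliography}

\end{document}
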